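\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\lam}{\lambda}
\newcommand{\del}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The full polynomial Carleson operator along the paraboloid]{The full polynomial Carleson operator along the paraboloid and other polynomial surfaces}
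\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Carleson operator, Radon transform, oscillatory integrals, inverse theorem, van der Corput estimates}
\subjclass[2020]{42B20, 42B25, 43A50, 44A12}

\begin{abstract}
We prove that the polynomial Carleson operator along the paraboloid in $\R^{n+1}$ is bounded on $L^p$ for all $n\geq 1$ and $1<p<\infty$, with the supremum taken over all real polynomial phases of a given degree. This confirms a conjecture of Pierce and Yung. The same bound holds along an arbitrary polynomial map, uniformly in its coefficients. The main new step is an inverse theorem at a single scale: a modulated Radon average has small norm unless, at many points, its phase is induced by one polynomial on the ambient space. We derive this from a rigidity theorem for measurable one-forms that are approximately polynomial along many translates of the surface.
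\end{abstract}

\maketitle

\section{Introduction}

Carleson \cite{Car} obtained the almost everywhere convergence of Fourier series of $L^2$ functions by estimating the operator
\[ f\mapsto \sup_{\lam\in\R}\Big|\mathrm{p.v.}\int f(x-y)e^{i\lam y}\frac{dy}{y}\Big|. \]
His theorem was extended to $L^p$ by Hunt \cite{Hunt} and to higher dimensions by Sj\"olin \cite{Sjo}, and it received new proofs from Fefferman \cite{Fef} and from Lacey and Thiele \cite{LT}. Stein proposed replacing the linear phase by a polynomial. To state the outcome, call $K\in C^1(\R^n\setminus\{0\})$ a Calder\'on--Zygmund kernel if
\begin{equation}\label{CZ}
|K(y)|\leq |y|^{-n},\quad |\nabla K(y)|\leq |y|^{-n-1},\quad \Big|\int_{a<|y|<b}K(y)\,dy\Big|\leq 1\quad(0<a<b).
\end{equation}

\begin{letterthm}\label{thmA}
For $n,d\geq 1$ and $1<p<\infty$, the operator
\[ f\mapsto \sup_{\deg P\leq d}\ \sup_{0<a<b}\Big|\int_{a<|y|<b}f(x-y)e^{iP(y)}K(y)\,dy\Big|, \]
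in which $P$ ranges over real polynomials, is bounded on $L^p(\R^n)$.
\end{letterthm}

Phases without linear terms were treated by Stein and Wainger \cite{SW}. The general case is due to Lie \cite{Lie} for $n=1$, and to Lie \cite{Lie2} and Zorin-Kranich \cite{ZK} for all $n$.

\subsection{The Radon setting}
Pierce and Yung \cite{PY} introduced the analogous operator along the paraboloid,
\begin{equation}\label{PYop}
f\mapsto \sup_{P\in\mathcal{P}}\Big|\int_{\R^n}f(x-y,t-|y|^2)e^{iP(y)}K(y)\,dy\Big|.
\end{equation}
They conjectured that it is bounded on $L^p(\R^{n+1})$, $1<p<\infty$, when $\mathcal P$ consists of all real polynomials of degree at most $d$. They proved this bound when $n\geq 2$ and $\mathcal P$ is spanned by fixed polynomials $p_2,\dots,p_d$, with $p_j$ homogeneous of degree $j$ and $p_2$ not a nonzero multiple of $|y|^2$.

Anderson, Maldague, Pierce and Yung \cite{AMPY} extended that result to other nondegenerate quadrics. Zhang \cite{Zhang} treated the span of $y_1^3,y_2^3$ for $n=2$, and Zhu \cite{Zhu} treated large spaces of homogeneous polynomials of one degree for $n\geq 2$. For $n=1$, after partial results in \cite{GPRY}, the phases $\lam y^3$ were handled by Beltran, Guo and Hickman \cite{BGH}, and general non-resonant monomials by Hsu and Lie \cite{HL1}. None of these operators has a modulation symmetry.

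Becker \cite{Bec} obtained the first bounds for \eqref{PYop} in a modulation invariant case, for $n\geq 2$ and a restricted range of $p$. Hsu and Lie \cite{HL2} then treated the span of $y_1,\dots,y_{n-1},|y|^2$ for all $n\geq 1$ and $1<p<\infty$. These works stop short of allowing all linear phases, because \eqref{PYop} then becomes invariant under multiplication of $f$ by $e^{i\lam(|x|^2+t)}$. In particular, the case $n=1$, $P(y)=\lam y$ is posed as an open problem in \cite{HL2}. The case $n=1$, $P(y)=\lam_3y^3+\dots+\lam_dy^d$ is posed in \cite{BGH} and \cite{HL1}.

\subsection{Statement of results}
We prove the conjecture in full, and with the paraboloid replaced by any polynomial map.

\begin{thm}\label{main}
Let $n,\nu,d\geq 1$ and $1<p<\infty$. Let $\gamma:\R^n\to\R^\nu$ be a polynomial map of degree at most $d$, let $K$ satisfy \eqref{CZ}, and set
\[ \cC_\gamma f(x)=\sup_{\deg P\leq d}\ \sup_{0<a<b}\Big|\int_{a<|y|<b}f(x-\gamma(y))e^{iP(y)}K(y)\,dy\Big|, \]
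where $P$ ranges over all real polynomials on $\R^n$ of degree at most $d$. Then
\[ \|\cC_\gamma f\|_{L^p(\R^\nu)}\leq C\|f\|_{L^p(\R^\nu)}, \]
with $C$ depending only on $n$, $d$ and $p$.
\end{thm}

The kernels in \cite{PY} are distributions with bounded Fourier transform. As is well known, such a kernel satisfies \eqref{CZ} up to a constant factor, and it differs from a limit of its truncations by a multiple of the Dirac mass. So the choice $\gamma(y)=(y,|y|^2)$ gives the conjecture as originally stated. The choice $\gamma(y)=y$ gives Theorem \ref{thmA}, which we do not use.

It will be enough to consider the canonical map
\[ \Ga(y)=(y^\alpha)_{1\leq|\alpha|\leq d}\in\R^m. \]
Up to a constant term, every phase is $\theta\Ga(y)$ for a row vector $\theta\in\R^m$. Our second result identifies the only obstruction to decay at a single scale.

\begin{thm}\label{single}
There are $d_*$, $C$ and $c>0$, depending only on $n$ and $d$, with the following property. Let $\phi$ be supported in the unit ball of $\R^n$ with $\|\phi\|_{C^1}\leq1$, let $\theta:\R^m\to\R^m$ be bounded and measurable, and set
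\begin{equation}\label{Tdef}
Tf(x)=\int_{\R^n}f(x-\Ga(y))e^{i\theta(x)\Ga(y)}\phi(y)\,dy.
\end{equation}
Let $E\subset[0,1)^m$ and $\Lambda\geq1$. Suppose that for every real polynomial $Q$ on $\R^m$ of degree at most $d_*$,
\begin{equation}\label{noncon}
\Big|\Big\{x\in E:\ \sup_{|y|\leq1}|\theta(x)\Ga(y)-Q(x)+Q(x-\Ga(y))|<\Lambda\Big\}\Big|\leq\Lambda^{-1}.
\end{equation}
Then $\|Tf\|_{L^2(E)}\leq Ce^{-c\sqrt{\log\Lambda}}\|f\|_{L^2(\R^m)}$.
\end{thm}

We do not claim that this rate is sharp. It suffices because the passage to Theorem \ref{main} loses only powers of $\log\Lambda$. One step of the proof is a compactness argument, so the constants are not explicit.

\subsection{Outline of the paper}
Section \ref{sec_anatomy} describes the strategy and the sources of its ideas. Sections \ref{sec_vdc} and \ref{sec_mart} collect preliminary estimates. In Section \ref{sec_main} we deduce Theorem \ref{main} from Theorem \ref{single}. In Section \ref{sec_single} we reduce Theorem \ref{single} to three propositions. The two that concern oscillatory integrals are proved in Section \ref{sec_local}, and the rigidity statement is proved in Section \ref{sec_rigid}.

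\section{Anatomy of the proof}\label{sec_anatomy}

Suppose that $\theta(x)\Ga(y)=Q(x)-Q(x-\Ga(y))$ for a polynomial $Q$. Then the operator \eqref{Tdef} is an unmodulated average conjugated by $e^{iQ}$, and it has no decay however large $\theta$ is. Polynomials on $\R^m$ therefore play the role of frequencies. The difficulty is that the phase at a point $x$ sees $Q$ only on the surface $x-\Ga(\R^n)$, and so does not single out a frequency.

We deal with this by letting the frequency attached to $x$ depend on the density level. For each $k$ we select polynomials that match $\theta$ on a proportion $2^{-k}$ of some cube. Two very different polynomials can both match $\theta$ only near an algebraic variety, so outside an exceptional set only $O(4^k)$ of them are relevant at any point. Theorem \ref{single} supplies decay in $k$, and the rest of the argument loses only powers of $k$.

This part follows the scheme of Fefferman \cite{Fef}, with the distance between polynomials measured by their oscillation as in \cite{Lie,ZK}. We use random sampling to carry out Fefferman's counting argument. Becker \cite{Bec} first adapted the scheme to the paraboloid. Single-scale decay estimates are also the starting point in \cite{HL2} and \cite{Zhang}.

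The proof of Theorem \ref{single} is a descent on the size $\lam$ of the part of $\theta$ that is still unexplained. We cut the surface into pieces slightly longer than $1/\lam$, on which both surface and phase are linear. (Linearization on short arcs is also the first step in \cite{HL1}.) If $T$ has large norm, this produces a local frequency $\xi(z)$ with
\begin{equation}\label{agree}
(\theta(x)-\xi(z))D\Ga(y)=O(\lam^{1-c}),\qquad x=z+\Ga(y),
\end{equation}
for many $(z,y)$, where $D\Ga$ is the Jacobian matrix. We then show that a solution of \eqref{agree} on a set of small measure must be close to an exact polynomial solution on a set that is not much smaller. Distinct exact solutions make almost orthogonal contributions, so $\lam$ is replaced by $\lam^{1-c}$ at the cost of a summable additive error.

An exact solution $\xi$, viewed as a one-form, need not be closed. For example, the coordinates $u=z_1$, $v=z_2+z_1^2$ turn the parabolas $x-(y,y^2)$ into lines, and $u\,\ud v-v\,\ud u$ is constant along each line. We therefore work with translations twisted by a one-form. The uncertainty principle forces its exterior derivative to decrease along with $\lam$, and at the end of the descent the form is close to some $\ud Q$.

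The statement about \eqref{agree} is a real-variable relative of the low-degree tests of Arora and Sudan \cite{AS}, although the proof is different. We pass to an extremal sub-configuration, in the spirit of the spread sets of Kelley and Meka \cite{KM}. There a small set of pairs $(x,z)$ cannot be distinguished from the set of all pairs by products $\alpha(x)\beta(z)$. A Young measure limit then solves the equation exactly and almost everywhere, and such solutions are polynomials.

\section{Preliminary lemmas: Van der Corput estimates}\label{sec_vdc}

Constants $C,c>0$ and implied constants depend only on $n,d$, and on $p$ where it occurs. They may change from line to line, also in exponents. Sets and functions are Borel, and an unlabelled operator norm is the norm on $L^2$. For a polynomial $P$, possibly vector-valued, $\|P\|$ is the sum of the moduli of its coefficients. The monomials are linearly independent, so $\|vD\Ga\|\simeq|v|$ for $v\in\R^m$.

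We quote the following from \cite[Propositions 2.1 and 2.2]{SW}; see \cite[Section 3]{PY} for the inclusion of the constant term in \eqref{sub}.

\begin{lemma}
Fix a Euclidean ball $B$ and a bound on the degree. For real polynomials $P$, convex sets $\Omega\subset B$ and $t>0$,
\begin{align}
\Big|\int_\Omega e^{iP}\psi\Big|&\lesssim \|P-P(0)\|^{-c}\|\psi\|_{C^1},\label{vdc}\\
|\{x\in B:|P(x)|\leq t\}|&\lesssim (t/\|P\|)^c.\label{sub}
\end{align}
\end{lemma}

The bound \eqref{sub} also holds for vector-valued $P$. It implies that for each $c_1>0$ there is $c>0$ with
\begin{equation}\label{subint}
\int_B(1+|P|)^{-c_1}\lesssim(1+\|P\|)^{-c}.
\end{equation}

Let $\mu_\psi$ denote the push-forward of $\psi(y)\,dy$ under $\Ga$.

\begin{lemma}\label{smooth}
Let $\psi$ be supported in a fixed ball with $\|\psi\|_{C^1}\leq1$. Then $|\widehat{\mu_\psi}(\zeta)|\lesssim(1+|\zeta|)^{-c}$, and the following hold for $\mu_\psi$ and for its reflection.
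\begin{enumerate}
\item[(i)] $\|\mu_\psi*(f(\cdot+h)-f)\|_2\lesssim|h|^c\|f\|_2$.
\item[(ii)] If $\R^m$ is tiled by translates of a box of Euclidean diameter $O(\rho)$, and $f$ has mean zero on each tile, then $\|\mu_\psi*f\|_2\lesssim\rho^c\|f\|_2$.
\item[(iii)] For some $q>2$, convolution with $\mu_\psi$ maps $L^2$ to $L^q$ and $L^{q'}$ to $L^2$. It is compact on $L^2$ of any bounded set.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier decay is \eqref{vdc}. It gives (i) by Plancherel's theorem and (iii) by the Sobolev and Rellich theorems. If $\EE$ averages over tiles, then $\|g-\EE g\|_2\lesssim\sup_{|h|\lesssim\rho}\|g(\cdot+h)-g\|_2$. So (ii) follows from (i) by duality.
\end{proof}

We also use that $M_\Ga f(x)=\sup_{r>0}r^{-n}\int_{|y|\leq r}|f(x-\Ga(y))|\,dy$ is bounded on $L^p(\R^m)$ for $1<p\leq\infty$; see \cite[Chapter XI]{Stein}.

\section{Preliminary lemmas: Martingale decomposition}\label{sec_mart}

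In this section and the next, distances and balls $B(x,r)$ refer to the metric defined by $|x|_\Ga=\max_\alpha|x_\alpha|^{1/|\alpha|}$. Note that $|\Ga(y)|_\Ga\leq|y|$. A \emph{cube} $I$ of scale $s(I)=s\in\Z$ is a product of half-open dyadic intervals of lengths $2^{s|\alpha|}$. The cube of scale $s$ containing $x$ is $I_s(x)$. We write $I^*$ and $I^{**}$ for the balls concentric with $I$ of radii $4\cdot2^s$ and $9\cdot2^s$. Let $\EE_t$ average over cubes of scale $t$, and put $\DD_t=\EE_{t-1}-\EE_t$.

Fix $s_0\geq1$; no estimate will depend on it. An \emph{interval} is a set of consecutive integers in $[-s_0,s_0]$. Suppose that
\begin{equation}\label{Ks}
K_s(y)=2^{-ns}\phi_s(2^{-s}y),\quad \operatorname{supp}\phi_s\subset\{|y|\leq1\},\quad\|\phi_s\|_{C^1}\lesssim1,\quad\int\phi_s=0.
\end{equation}
Let $H_sf=\mu_{K_s}*f$ and $H^*f=\sup_J|\sum_{s\in J}H_sf|$, the supremum being over intervals. We treat $H^*$ by a martingale version of the decomposition of \cite{DR}. First,
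\begin{equation}\label{HD}
\|H_s\DD_t\|+\|\DD_tH_s\|\lesssim2^{-c|s-t|}.
\end{equation}
For $t\leq s$ the bound for $H_s\DD_t$ is Lemma \ref{smooth}(ii), rescaled. For $t>s$, the function $\DD_tf$ is constant on cubes of scale $t-1$. Hence $H_s\DD_tf$ vanishes except within distance $2^s$ of their boundaries, a set of relative measure $O(2^{s-t})$. The same arguments apply to the adjoint of $H_s$.

For $u,v\in\Z$ define
\[ H_{u,v}f=\sup_J\Big|\sum_{s\in J}\DD_{s+v}H_s\DD_{s+u}f\Big|. \]
Then $H^*f\leq\sum_{u,v}H_{u,v}f$. Doob's inequality, orthogonality and \eqref{HD} give
\begin{equation}\label{Huv}
\|H_{u,v}f\|_2\lesssim2^{-c(|u|+|v|)}\|f\|_2.
\end{equation}

\begin{lemma}\label{tree}
Let $J(x)$, $x\in E$, be nonempty intervals such that
\[ |\{x\in E\cap I:\min J(x)\leq s(I)\}|\leq\del|I|\quad\text{for every cube $I$.} \]
Then $\|\sum_{s\in J(x)}H_sf(x)\|_{L^2(E)}\lesssim\del^c\|f\|_2$.
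\end{lemma}

\begin{proof}
Let $F_v=\sum_{|s|\leq s_0}\DD_{s+v}H_sf$. By \eqref{Huv}, $\|F_v\|_2\lesssim2^{-c|v|}\|f\|_2$. If $J(x)=[a,b]$, then
\[ \sum_{s\in J(x)}H_sf(x)=\sum_v\big(\EE_{a+v-1}F_v(x)-\EE_{b+v}F_v(x)\big). \]
Suppose the $v$-th term exceeds $2t$ in modulus. Then $x$ lies in a maximal cube $I$ on which $|F_v|$ has average greater than $t$, and $a\leq s(I)+|v|+1$. By the hypothesis, applied to an ancestor of $I$, such points of $E$ fill a proportion at most $\min(1,C2^{C|v|}\del)$ of $I$. Integrating in $t$ and using Doob's inequality, we see that the $v$-th term has $L^2(E)$ norm $\lesssim\min(1,2^{C|v|}\del)^{1/2}2^{-c|v|}\|f\|_2$. Now sum in $v$.
\end{proof}

\begin{lemma}\label{loglemma}
Let $1<p<\infty$ and $N\geq2$. Let $(f_j)$ be a finite family of functions of which at most $N$ are nonzero at any point. Then
\[ \|\sup_jH^*f_j\|_p\lesssim(\log N)^4\|\sup_j|f_j|\|_p. \]
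\end{lemma}

\begin{proof}
We use the vector-valued Calder\'on--Zygmund theorem (cf.\ \cite{GLY}) in the following form. Let $X,Y$ be finite-dimensional normed spaces and $1<q<\infty$. Suppose $U:L^q(X)\to L^q(Y)$ is linear with norm at most $B$, and $\int_{\R^m\setminus I^*}|Ub|\leq B\|b\|_1$ whenever $b$ is supported in a cube $I$ and has mean zero. Then $U$ has weak $(1,1)$ constant at most $CB$, with $C$ independent of $q,X,Y$. (To estimate $|\{|Uf|>t\}|$, decompose $f$ at height $ct/B$.)

Fix $u,v$, and put $w=1+|u|+|v|$ and $U_s=\DD_{s+v}H_s\DD_{s+u}$. For $b$ as above, $U_sb=0$ if $s+u>s(I)$, while $U_sb$ is supported in $I^*$ if $\max(s,s+v)\leq s(I)$. This leaves $O(w)$ values of $s$, and each $U_s$ is dominated by a positive operator of norm $O(1)$ on $L^1$. The same is true of the adjoints. So the $\ell^\infty$-valued operator $f\mapsto(\sum_{s\in J}U_sf)_J$ and its adjoint have weak $(1,1)$ constant $O(w)$. By interpolation with \eqref{Huv} and duality,
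\[ \|H_{u,v}f\|_p\lesssim2^{-cw}\|f\|_p,\qquad\|H_{u,v}f\|_q\lesssim qw\|f\|_q\quad(4\leq q<\infty). \]
Take $q=4p+\log N$. The second bound holds on $L^q(\ell^q)$ by Fubini's theorem. It then holds on $L^p(\ell^q)$, by the Calder\'on--Zygmund theorem and interpolation. The first bound holds on $L^p(\ell^p)$. Since $N^{1/q}\lesssim1$,
\[ \|\sup_jH_{u,v}f_j\|_p\lesssim\min(w\log N,\,N2^{-cw})\,\|\sup_j|f_j|\|_p. \]
Summing in $u$ and $v$ proves the lemma.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec_main}

In this section we assume Theorem \ref{single}.

\subsection{Initial reductions}
We may suppose $\gamma(0)=0$, so that $\gamma=L\Ga$ with $L$ linear. Assume the theorem for $\Ga$, and restrict the truncations to $b\leq b_0$. For $w\in\R^\nu$ apply it to the function $x\mapsto f(w+Lx)$, cut off to $|x|\leq R+C(b_0)$. On $|x|\leq R$ the resulting maximal function is $\cC_\gamma f(w+Lx)$. Integrating $p$-th powers in $w$, and letting first $R$ and then $b_0$ tend to infinity, gives the theorem for $\gamma$. So we take $\gamma=\Ga$.

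Choose $\eta\in C_c^\infty(\{1/4<|y|<1\})$ with $\sum_s\eta(2^{-s}y)=1$. Let $\chi_s=2^{-ns}\chi(2^{-s}\cdot)$, where $\chi$ is a bump function on the unit ball with integral one. By \eqref{CZ} there is a bounded sequence $(b_s)$ with $b_s-b_{s-1}=\int K\eta(2^{-s}\cdot)$. The kernels
\[ K_s=K\eta(2^{-s}\cdot)-b_s\chi_s+b_{s-1}\chi_{s-1} \]
satisfy \eqref{Ks}. The correction terms telescope, so each truncation of $K$ may be replaced by a sum of consecutive $K_s$ with an error $O(M_\Ga f)$.

We restrict the suprema to finite sets and linearize them. This gives a bounded function $\theta(x)$ and intervals $J(x)$. Put
\[ T_sf(x)=\int f(x-\Ga(y))e^{i\theta(x)\Ga(y)}K_s(y)\,dy. \]

\begin{prop}\label{major}
Every bounded set $G\subset\R^m$ has a subset $G'$ with $|G'|\geq|G|/2$ such that $\|\sum_{s\in J(x)}T_sf(x)\|_{L^p(G')}\lesssim\|f\|_p$ for $1<p<\infty$.
\end{prop}

Taking $G$ inside a level set of the sum gives weak type $(p,p)$ bounds, uniformly in the linearization. Theorem \ref{main} then follows from the Marcinkiewicz theorem. It remains to prove the proposition.

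\subsection{Decomposition according to density}
The letter $Q$ now denotes real polynomials on $\R^m$ of degree at most $d_*$. Set
\[ \Delta_s(x,Q)=\sup_{|y|\leq2^s}|\theta(x)\Ga(y)-Q(x)+Q(x-\Ga(y))|. \]
This is nondecreasing in $s$, and $|\Delta_s(x,Q)-\Delta_s(x,Q')|\leq\osc_{B(x,2^s)}(Q-Q')$. By rescaling and the equivalence of norms on polynomials,
\begin{gather}
\Delta_s(x,Q)\lesssim2^{s-s'}\Delta_{s'}(x,Q)\qquad(s\leq s'),\label{Dscale}\\
(r/r')^C\osc_{B'}Q\lesssim\osc_BQ\lesssim(r/r')\osc_{B'}Q\label{oscale}
\end{gather}
for balls $B\subset B'$ of radii $r\leq r'$. Also
\begin{equation}\label{replace}
|T_sf(x)-e^{iQ(x)}H_s(e^{-iQ}f)(x)|\lesssim\min(1,\Delta_s(x,Q))M_\Ga f(x).
\end{equation}

For $k\geq1$ and $|s(I)|\leq s_0$, let
\[ F_k(I,Q)=\{x\in G\cap I:\Delta_{s(I)}(x,Q)<2^k\}. \]
Call $(I,Q)$ \emph{$k$-heavy} if $|F_k(I,Q)|>2^{-k}|I|$. Let $\sigma_k(x)$ be the largest $s\in[-s_0,s_0]$ for which there is a $k$-heavy pair $(I,Q)$ with
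\begin{equation}\label{witness}
I_s(x)\subset I,\qquad\Delta_s(x,Q)<2^k.
\end{equation}
If there is none, or if $k=0$, put $\sigma_k(x)=-\infty$. These conditions are open in $Q$, so $\sigma_k$ is measurable. It is nondecreasing in $k$. Taking $Q=0$ shows that it eventually equals $s_0$ at almost every point of $G$. So the intervals
\[ J_k(x)=J(x)\cap(\sigma_{k-1}(x),\sigma_k(x)],\qquad k\geq1, \]
partition $J(x)$.

Suppose $k\geq2$ and $(I,Q)$ is $(k-1)$-heavy. Then $\sigma_{k-1}\geq s(I)$ on $F_{k-1}(I,Q)$. Hence the set $\{x\in G\cap I:\sigma_{k-1}(x)<s(I)\}$ satisfies \eqref{noncon} with $\Lambda=2^{k-1}$, after $I$ is rescaled to $[0,1)^m$. We apply Theorem \ref{single} and sum over the cubes of one scale to get
\begin{equation}\label{onescale}
\|\one_{G\cap\{\sigma_{k-1}<s\}}T_s\|\lesssim e^{-c\sqrt k}.
\end{equation}
For $k=1$ this bound is trivial, as is the next one.

\begin{lemma}\label{sparse}
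For a cube $I$ and a polynomial $Q$, let $Y_k(I,Q)$ be the set of $x\in G\cap I$ for which there is $s(x)\in[-s_0,s_0]$ with $\sigma_{k-1}(x)<s(x)\leq s(I)$ and $\Delta_{s(x)}(x,Q)<2^{k-1}$. Then $|Y_k(I,Q)|\lesssim2^{-k}|I|$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ consist of the cubes $I'\subset I$ of scale at most $s_0$ that contain $I_{s(x)}(x)$ for some $x\in Y_k(I,Q)$. By the definition of $\sigma_{k-1}$, no pair $(I',Q)$ with $I'\in\mathcal I$ is $(k-1)$-heavy.

Given $x\in Y_k(I,Q)$, let $I'$ be the smallest member of $\mathcal I$ containing $x$, and let $L$ be the child of $I'$ containing $x$. Then $x\in F_{k-1}(I',Q)$, and this set has measure $\lesssim2^{-k}|L|$. The distinct cubes $L$ so obtained are disjoint, because a cube $L\notin\mathcal I$ of this kind cannot contain a member of $\mathcal I$. Summing over them proves the lemma.
\end{proof}

\subsection{Selection of the polynomials}
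Let $N=C_04^k$, where $C_0$ is a large integer.

\begin{lemma}\label{tops}
For each $k$ there are a set $X_k$ with $|X_k|\leq2^{-k-1}|G|$ and finitely many pairs $(I_j,Q_j)$ with $\sum_j\one_{I_j^*}\leq N$, such that each $x\in G\setminus X_k$ with $\sigma_k(x)>-\infty$ has an index $j=j(x)$ satisfying
\[ I_{\sigma_k(x)}(x)\subset I_j,\qquad\Delta_{\sigma_k(x)}(x,Q_j)\leq N^C. \]
\end{lemma}

\begin{proof}
Run through the cubes $I$ that meet $G$ and have $|s(I)|\leq s_0$, in order of decreasing scale. At $I$, keep selecting $k$-heavy pairs $(I,Q)$ as long as both of the following can be met: fewer than $N$ pairs $(I_j,Q_j)$ with $I_j\supset I$ have been selected, and $\osc_{I^*}(Q-Q_j)>N^{C_1}$ for all of them. Put $F_j=F_k(I_j,Q_j)$.

Suppose $j'$ was selected before $j$ and $x\in F_j\cap F_{j'}$. Then $I_{j'}\supset I_j$, and $Q=Q_j-Q_{j'}$ satisfies $|Q(x)-Q(x-\Ga(y))|\leq2^{k+1}$ for $|y|\leq2^{s(I_j)}$. The linear map $Q\mapsto Q(x)-Q(x-\Ga(y))$ annihilates only constants, since the periods of a polynomial form a vector space and $\Ga(\R^n)$ spans $\R^m$. Rescaling and \eqref{sub} therefore give
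\[ |F_j\cap F_{j'}|\leq C(2^kN^{-C_1})^c|I_j|\leq2^{-k-1}N^{-1}|I_j| \]
if $C_1$ is large. There are fewer than $N$ such $j'$. So the $F_j$ have disjoint subsets of measure at least $2^{-k-1}|I_j|$, and $\sum_j|I_j|\leq2^{k+1}|G|$. The set $X_k=\{\sum_j\one_{I_j^{**}}\geq N\}$ has the required measure if $C_0$ is large.

Let $x\in G\setminus X_k$, and let $(I,Q)$ be a heavy pair satisfying \eqref{witness} with $s=\sigma_k(x)$. Fewer than $N$ selected pairs have $I_j\supset I$. Since the selection at $I$ stopped, one of them has $\osc_{I^*}(Q-Q_j)\leq N^{C_1}$. This $j$ has the required properties, and we let $j(x)$ be the first index that does.

Finally, discard all $j$ with $I_j\subset X_k$. Given $z$, consider the remaining $j$ with $z\in I_j^*$. The smallest of their cubes lies in all the corresponding $I_j^{**}$ and is not contained in $X_k$. So there are fewer than $N$ such $j$.
\end{proof}

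Define $G'=G\setminus\bigcup_kX_k$ and $\cT_kf(x)=\one_{G'}(x)\sum_{s\in J_k(x)}T_sf(x)$. Write $f_j=e^{-iQ_j}f\one_{I_j^*}$. By \eqref{replace}, \eqref{Dscale} and Lemma \ref{tops},
\[ |\cT_kf|\lesssim kM_\Ga f+\sup_jH^*f_j. \]
Lemma \ref{loglemma} now gives $\|\cT_kf\|_p\lesssim k^4\|f\|_p$ for every $1<p<\infty$. We will prove
\begin{equation}\label{L2goal}
\|\cT_k\|\lesssim k^Ce^{-c\sqrt k}.
\end{equation}
Interpolation and summation in $k$ then yield Proposition \ref{major}. From now on $k$ is fixed, and $x$ ranges over the points of $G'$ with $J_k(x)\neq\emptyset$. We put $l=C_2k$ and $l'=C_3k$, where the integers $C_2$ and then $C_3$ are chosen large.

\subsection{One scale at each point}
The next lemma is a $TT^*$ argument with a stopping time, in the manner of \cite{SW}.

\begin{lemma}\label{maximal}
$\|\sup_{s\in J_k(x)}|T_sf(x)|\|_{L^2(G')}\lesssim k^{1/2}e^{-c\sqrt k}\|f\|_2$.
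\end{lemma}

\begin{proof}
Choose $s(x)\in J_k(x)$. Let $E_s=\{x:s(x)=s\}$ and $E_{s,j}=\{x\in E_s:j(x)=j\}$. Define
\[ U_s=\one_{E_s}T_s,\qquad V_sf=\sum_j\one_{E_{s,j}}T_s\big(e^{iQ_j}\EE_{s-l}(e^{-iQ_j}f)\big). \]
We must estimate $\sum_sU_s$, and we first compare it with $\sum_sV_s$. On $E_{s,j}$,
\[ T_s(e^{iQ_j}g)(x)=e^{iQ_j(x)}\int g(x-\Ga(y))e^{iR_x(2^{-s}y)}K_s(y)\,dy, \]
where $R_x$ is a polynomial of bounded degree with $\|R_x\|\leq N^C$. Multiply $e^{iR_x}$ by a smooth cutoff and expand it in a Fourier series on $[-\pi,\pi]^n$. The coefficient at $a\in\Z^n$ is $O(N^C(1+|a|)^{-n-2})$, uniformly in $x$. By Lemma \ref{smooth}(ii), $\|\one_{E_{s,j}}T_se^{iQ_j}\DD_t\|\lesssim N^C2^{-c(s-t)}$ for $t\leq s$. Since $1-\EE_{s-l}=\sum_{t\leq s-l}\DD_t$,
\begin{equation}\label{UV}
\sum_s\|(U_s-V_s)f\|_2^2\lesssim N^C2^{-cl}\sum_j\|f_j\|_2^2\lesssim4^{-k}\|f\|_2^2.
\end{equation}

Now expand $\|\sum_sV_s^*g\|_2^2=\sum_{s,s'}\langle V_s^*g,V_{s'}^*g\rangle$. By \eqref{onescale}, \eqref{UV} and the disjointness of the $E_s$, the terms with $|s-s'|<2l$ contribute $O(ke^{-c\sqrt k}\|g\|_2^2)$. For the others, write
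\[ V_s^*g=\sum_{s(I)=s-l}\sum_jc_{I,j}e^{iQ_j}\one_I,\qquad|c_{I,j}|\,|I|\leq\int_I|T_s^*(g\one_{E_{s,j}})|. \]
The function $h_{I,j}=\sum_{s'\leq s-2l}V_{s'}(e^{iQ_j}\one_I)$ is $O(1)$ and is supported in $I^*$. We claim that $\|h_{I,j}\|_2\lesssim2^{-ck}|I|^{1/2}$.

By \eqref{UV} we may replace $V_{s'}$ by $U_{s'}$. The points within distance $2^{s-2l}$ of $\partial I$, together with $Y_k(I,Q_j)$, form a set of measure $O(2^{-k}|I|)$. At the remaining points outside $I$ the function vanishes. At the remaining points of $I$ it is either zero or $T_{s(x)}(e^{iQ_j})(x)$ with $\Delta_{s(x)}(x,Q_j)\geq2^{k-1}$, and this is $O(2^{-ck})$ by \eqref{vdc}. The claim follows.

Consequently $\|h_{I,j}\|_3\lesssim2^{-ck}|I|^{1/3}$ and $|\langle h_{I,j},g\rangle|\lesssim2^{-ck}|I|\inf_Ig^*$. Here $g^*=(M|g|^{3/2})^{2/3}$, and $M$ is the Hardy--Littlewood operator for our balls. Therefore
\[ \sum_s\Big|\sum_{s'\leq s-2l}\langle V_s^*g,V_{s'}^*g\rangle\Big|\lesssim2^{-ck}\sum_{s,j}\int|T_s^*(g\one_{E_{s,j}})|\,g^*\lesssim2^{-ck}\int|g|\,M_\Ga g^*. \]
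This is $O(2^{-ck}\|g\|_2^2)$, which completes the proof.
\end{proof}

\subsection{Separating the polynomials}
For $s\in J_k(x)$ let
\[ \cN_s(x)=\{j:\ B(x,2^s)\subset I_j^*,\ \osc_{B(x,2^s)}(Q_j-Q_{j(x)})\leq1\}. \]
This set contains $j(x)$, has at most $N$ elements, and shrinks as $s$ increases. For each of the $O(k)$ integers $0\leq a\leq\log_2N$, the scales $s\in J_k(x)$ with $2^a\leq\#\cN_s(x)<2^{a+1}$ form an interval $[s^-(x),s^+(x)]$, possibly empty. Put
\[ J'(x)=[s^-(x)+l',\,s^+(x)-l']. \]
In all we have removed $O(k^2)$ scales at each point, and Lemma \ref{maximal} controls them. To prove \eqref{L2goal} it thus suffices to show, for fixed $a$, that
\begin{equation}\label{forest}
\Big\|\sum_{s\in J'(x)}T_sf(x)\Big\|_{L^2(G')}\lesssim2^{-ck}\|f\|_2.
\end{equation}

Mark each index $j$ independently with probability $2^{-a-2}$. Let $E_\tau$ be the set of $x$ with $J'(x)\neq\emptyset$ such that $\tau$ is the only marked element of $\cN_{s^-(x)}(x)$ and also $\tau\in\cN_{s^+(x)}(x)$. These sets are disjoint. A given $x$ with $J'(x)\neq\emptyset$ lies in one of them with probability at least $2^a2^{-a-2}(1-2^{a+1}2^{-a-2})=1/8$. By taking expectations, it is enough to fix a marking and prove \eqref{forest} with $\bigcup_\tau E_\tau$ in place of $G'$.

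For $x\in E_\tau$ we have $\Delta_{s^+(x)}(x,Q_\tau)\leq N^C+1$. So \eqref{Dscale} gives
\begin{equation}\label{close}
\sum_{s\in J'(x)}\Delta_s(x,Q_\tau)\leq2^{-k}.
\end{equation}
In view of \eqref{replace}, our task is to prove
\begin{equation}\label{forest2}
\sum_\tau\Big\|\sum_{s\in J'(x)}H_s(e^{-iQ_\tau}f)(x)\Big\|_{L^2(E_\tau)}^2\lesssim2^{-ck}\|f\|_2^2.
\end{equation}

The marking gives the following separation. Let $\tau\neq\tilde\tau$, $x\in E_\tau$, $\tilde x\in E_{\tilde\tau}$, $s\in J'(x)$ and $\tilde s\in J'(\tilde x)$. Then
\begin{equation}\label{sep}
s\leq\tilde s,\quad|x-\tilde x|_\Ga\leq4\cdot2^{\tilde s}\quad\Longrightarrow\quad\osc_{B(x,2^s)}(Q_\tau-Q_{\tilde\tau})\gtrsim2^{l'}.
\end{equation}
Indeed, $B(x,2^{s^-(x)})\subset B(\tilde x,2^{s^+(\tilde x)})\subset I_{\tilde\tau}^*$, but $\tilde\tau\notin\cN_{s^-(x)}(x)$. So $Q_{\tilde\tau}-Q_{j(x)}$ oscillates by more than $1$ on $B(x,2^{s^-(x)})$. By \eqref{oscale} it oscillates by $\gtrsim2^{l'}$ on $B(x,2^s)$. On the latter ball $Q_\tau-Q_{j(x)}$ oscillates by at most $1$.

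\subsection{Completion of the $L^2$ estimate}
Let $\mathcal I_\tau$ be the family of cubes that have scale $s-l$ and meet $B(x,2^s)$, for some $x\in E_\tau$ and $s\in J'(x)$. They lie in $I_\tau^*$. Let $\cL_\tau$ consist of the maximal cubes among those that lie in a member of $\mathcal I_\tau$ and strictly contain no member. Then $\cL_\tau$ partitions $\bigcup\mathcal I_\tau$, and each member of $\mathcal I_\tau$ is a union of members of $\cL_\tau$. Let $\Pi_\tau$ be the orthogonal projection onto the span of the functions $e^{iQ_\tau}\one_L$, $L\in\cL_\tau$. We claim that
\begin{equation}\label{bessel}
\sum_\tau\|\Pi_\tau f\|_2^2\leq2\|f\|_2^2.
\end{equation}

Let $L\in\cL_\tau$ and $\tilde L\in\cL_{\tilde\tau}$, with $\tau\neq\tilde\tau$ and $L\subset\tilde L$. The parent of $L$ strictly contains a member of $\mathcal I_\tau$, which comes from some $(x,s)$ with $s\leq s(L)+l$. The cube $\tilde L$ lies in a member of $\mathcal I_{\tilde\tau}$, which comes from some $(\tilde x,\tilde s)$ with $\tilde s\geq s(L)+l$. These data satisfy the hypotheses of \eqref{sep}. Moreover $L$ and $B(x,2^s)$ lie in one ball of radius $O(2^{s(L)+l})$. Hence \eqref{oscale} gives $\osc_L(Q_\tau-Q_{\tilde\tau})\gtrsim2^{l'-Cl}$. If $C_3$ is large, \eqref{vdc} then yields
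\[ \Big|\int_Le^{i(Q_\tau-Q_{\tilde\tau})}\Big|\leq N^{-1}|L|. \]
So for any functions $h_\tau$ in the ranges of the $\Pi_\tau$,
\[ \Big\|\sum_\tau h_\tau\Big\|_2^2\leq\sum_\tau\|h_\tau\|_2^2+\frac1N\int\Big(\sum_\tau|h_\tau|\Big)^2\leq2\sum_\tau\|h_\tau\|_2^2, \]
where we used $\sum\one_{I_\tau^*}\leq N$. This is the dual form of \eqref{bessel}.

Write $e^{-iQ_\tau}f\one_{\bigcup\cL_\tau}=g_\tau+b_\tau$, where $g_\tau=e^{-iQ_\tau}\Pi_\tau f$. By \eqref{close},
\[ \{x\in E_\tau\cap I:\min J'(x)\leq s(I)\}\subset Y_k(I,Q_\tau) \]
for every cube $I$. Lemmas \ref{sparse} and \ref{tree}, together with \eqref{bessel}, show that the $g_\tau$ contribute $O(2^{-ck}\|f\|_2^2)$ to \eqref{forest2}.

The function $b_\tau$ has mean zero on each $L\in\cL_\tau$. If $x\in E_\tau$ and $s\in J'(x)$, then $B(x,2^s)$ is covered by such cubes of scale at most $s-l$. So $\DD_tb_\tau$ vanishes on this ball for $t>s-l$, and
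\[ \Big|\sum_{s\in J'(x)}H_sb_\tau(x)\Big|\leq\sum_{u\leq-l}\sum_vH_{u,v}b_\tau(x). \]
By \eqref{Huv}, the $b_\tau$ contribute at most $C2^{-cl}\sum_\tau\|f\one_{I_\tau^*}\|_2^2\lesssim2^{-cl}N\|f\|_2^2$. This proves \eqref{forest2}, and with it Theorem \ref{main}.

\section{The proof of Theorem \ref{single}}\label{sec_single}

From here on all distances are Euclidean, and $T,\theta,E$ are as in Theorem \ref{single}.

\subsection{Resonant forms}
We regard a polynomial map $A:\R^m\to\R^m$, with values in row vectors, as a one-form, and write $\ud A$ for its exterior derivative. Call $A$ \emph{resonant} if there is a polynomial map $A^\sharp$ such that
\begin{equation}\label{resonant}
A^\sharp(z+\Ga(y))D\Ga(y)=A(z)D\Ga(y)\qquad\text{for all }z,y.
\end{equation}
The resonant forms make up a vector space $\cA$, on which $A\mapsto A^\sharp$ is well defined, linear and injective. Integrating \eqref{resonant} along any path in the surface $x-\Ga(\R^n)$ gives
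\begin{equation}\label{lineint}
\int_{x-\Ga(y)}^{x-\Ga(y')}A=A^\sharp(x)(\Ga(y)-\Ga(y')).
\end{equation}
For $A\in\cA$, $E'\subset E$ and $\xi:\R^m\to\R^m$, define
\begin{align*}
E(A,\lam)&=\{x\in E:|\theta(x)-A^\sharp(x)|\leq\lam\},\\
\Omega(E',\xi,t)&=\{(z,y):|y|\leq2,\ x=z+\Ga(y)\in E',\ |(\theta(x)-\xi(z))D\Ga(y)|\leq t\}.
\end{align*}
We need three propositions.

\begin{prop}[Orthogonality]\label{orth}
If $\lam\geq1$ and $A,\tilde A\in\cA$ satisfy $\|\ud A\|,\|\ud\tilde A\|\leq\lam^2$, then
\[ \|\one_{E(A,\lam)}TT^*\one_{E(\tilde A,\lam)}\|\lesssim(\lam/\|A-\tilde A\|)^c. \]
\end{prop}

\begin{prop}[Local frequencies]\label{local}
There is $b\in(0,1)$ such that the following holds for $\lam\geq C$. Let $A\in\cA$ satisfy $\|\ud A\|\leq\lam^2$, let $E'\subset E(A,\lam)$, and suppose $\|\one_{E'}T\|\geq\del$, where $e^{-\sqrt{\log\lam}}\leq\del\leq1/2$. Then $\|\ud A\|\leq\lam^{2-b}$, and there is a measurable $\xi$ with $|\Omega(E',\xi,\lam^{1-b/3})|\geq\del^C$.
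\end{prop}

\begin{prop}[Rigidity]\label{rigid}
There is $d_*$ such that all resonant forms have degree less than $d_*$. If $t>0$, $0<\del\leq1/2$ and $|\Omega(E',\xi,t)|\geq\del$, then there is $A\in\cA$ with
\[ |E'\cap E(A,Lt)|\geq1/L,\qquad\text{where }L=\exp(C\log^2(1/\del)). \]
\end{prop}

In particular $\cA$ is finite-dimensional, and so $\|A\|\simeq\|A^\sharp\|$.

\subsection{The descent}
Assuming these propositions, we prove Theorem \ref{single}. Let
\[ \Phi(\lam)=\sup\{\|\one_{E(A,\lam)}T\|:\ A\in\cA,\ \|\ud A\|\leq\lam^2\}. \]
We claim that for some $c_0>0$ and all $\lam\geq C$,
\begin{equation}\label{descent}
\Phi(\lam)\leq\Phi(\lam^{1-b/9})+2\del,\qquad\del=e^{-c_0\sqrt{\log\lam}}.
\end{equation}

Fix $A$ as in the supremum, and put $\lam_1=\lam^{1-b/4}$. Suppose $E'\subset E(A,\lam)$ has $\|\one_{E'}T\|\geq\del$. Apply Proposition \ref{local} and then Proposition \ref{rigid}, in which we may take $L=\lam^{Cc_0^2}$. If $c_0$ is small, we obtain $A_1\in\cA$ with $|E'\cap E(A_1,\lam_1)|\geq1/L$. Starting from $E(A,\lam)$ and removing such sets one at a time, we reach a partition
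\[ E(A,\lam)=E_0\cup E_1\cup\dots\cup E_J,\qquad J\leq L, \]
where $\|\one_{E_0}T\|\leq\del$, while $E_j\subset E(A_j,\lam_1)$ and $|E_j|\geq1/L$ for $j\geq1$.

We may assume $J\geq1$. Then Proposition \ref{local} also gives $\|\ud A\|\leq\lam^{2-b}$. On $E_j$ we have $|A_j^\sharp-A^\sharp|\leq2\lam$, so $\|A_j-A\|\lesssim L^C\lam$ by \eqref{sub}. For small $c_0$ it follows that $\|\ud A_j\|\leq\lam_1^2$.

Join two indices $j,j'\geq1$ by an edge if $\|A_j-A_{j'}\|\leq\lam^{1-b/8}$. The union of the sets $E_{j'}$ over the connected component of $j$ lies in
\[ E(A_j,\lam_1+CL\lam^{1-b/8})\subset E(A_j,\lam^{1-b/9}). \]
Split $TT^*$ on $E_1\cup\dots\cup E_J$ into its diagonal blocks, one for each component, and the rest. Proposition \ref{orth} bounds the rest, and we get
\[ \|\one_{E_1\cup\dots\cup E_J}T\|^2\leq\Phi(\lam^{1-b/9})^2+CL^2\lam^{-cb}. \]
The last term is at most $\del^2$ if $c_0$ is small and $\lam$ is large. This proves \eqref{descent}.

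Since $\theta$ is bounded, $E(0,\lam)=E$ for all sufficiently large $\lam$. Summing \eqref{descent} along the sequence $\lam^{(1-b/9)^{-j}}$, $j\geq1$, therefore gives
\[ \|\one_ET\|\leq\Phi(\lam)+Ce^{-c_0\sqrt{\log\lam}}\qquad(\lam\geq C). \]
We may suppose $\Lambda$ is large, and we take $\lam=\Lambda^{1/3}$. Given $A\in\cA$ with $\|\ud A\|\leq\lam^2$, let $Q(z)=\int_{[0,z]}A$. This polynomial has degree at most $d_*$. By \eqref{lineint} and Stokes' theorem,
\[ \theta(x)\Ga(y)=Q(x)-Q(x-\Ga(y))+O(\lam^2)\qquad(x\in E(A,\lam),\ |y|\leq1). \]
So \eqref{noncon} gives $|E(A,\lam)|\leq\Lambda^{-1}$. Now $|Tf|\leq\mu_\chi*|f|$ for a fixed bump function $\chi$, and Lemma \ref{smooth}(iii) with H\"older's inequality gives $\Phi(\lam)\lesssim\Lambda^{-c}$. Theorem \ref{single} follows.

\section{Proof of Propositions \ref{orth} and \ref{local}}\label{sec_local}

\subsection{Twisted translations}
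Fix $\lam\geq1$ and $A\in\cA$ with $\|\ud A\|\leq\lam^2$, and put $\eta=\theta-A^\sharp$. All points that matter lie in a fixed ball, on which $|\ud A|\lesssim\lam^2$. Define
\[ \cU_hf(z)=f(z+h)\exp\Big(-i\int_{[z,z+h]}A\Big). \]
This operator is unitary, with adjoint $\cU_{-h}$.

Let $\psi(t)=\prod_{j=1}^n\psi_1(t_j)$ be supported in $|t|\leq1$, where $\psi_1\geq0$ is smooth with integral one. Given $0<r\leq1$, replace $y$ by $y+rt$ in \eqref{Tdef} and average in $t$ against $\psi$. Write
\[ z=x-\Ga(y),\qquad v=v(y,t)=\Ga(y)-\Ga(y+rt)=-rD\Ga(y)t+O(r^2). \]
By \eqref{lineint}, $A^\sharp(x)v$ is the integral of $A$ over an arc from $z$ to $z+v$. This arc and its chord bound a surface of area $O(r^3)$. So $A^\sharp(x)v=\int_{[z,z+v]}A+O(\lam^2r^3)$. Since also $\phi(y+rt)=\phi(y)+O(r)$, we obtain for $x\in E$
\begin{multline}\label{arcs}
|Tf(x)|\leq\int_{|y|\leq1}\Big|\int\cU_vf(z)e^{-i\eta(x)v}\psi(t)\,dt\Big|\,dy\\
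+C(r+\lam^2r^3)\int_{|y|\leq3}|f(x-\Ga(y))|\,dy.
\end{multline}

The next lemma is a twisted form of velocity averaging \cite{GLPS}.

\begin{lemma}\label{twisted}
For $|h|\leq1/\lam$ we have $\|\one_{E(A,\lam)}T(1-\cU_h)\|\lesssim(\lam|h|)^c$.
\end{lemma}

\begin{proof}
Put $\ep=(\lam|h|)^{1/2}$ and $r=\ep/\lam$, so that $|h|=\ep r$. Apply \eqref{arcs} to $f-\cU_hf$. On $E(A,\lam)$ we have $e^{-i\eta(x)v}=1+O(\ep)$. Up to an error $O(\ep^2\|f\|_2^2)$, the square of the norm in question is therefore controlled by
\[ \int_{|y|\leq1}\int_{|z|\leq C}\Big|\int\cU_v(f-\cU_hf)(z)\psi(t)\,dt\Big|^2dz\,dy. \]

Cover the range of $z$ by boundedly overlapping balls of radius $r$. If $z_0$ is the center of one of them, let $\varphi(z)=\int_{[z_0,z]}A$. By Stokes' theorem, $e^{-i\varphi}\cU_ve^{i\varphi}$ and $e^{-i\varphi}\cU_he^{i\varphi}$ act near this ball as ordinary translations, up to factors $1+O(\ep^2)$. We may thus replace them by translations, applied to the restriction of $e^{-i\varphi}f$ to $|z-z_0|\leq Cr$.

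By Plancherel's theorem it remains to bound, uniformly in $\zeta$,
\[ |1-e^{i\zeta h}|^2\int_{|y|\leq1}\Big|\int e^{i\zeta v(y,t)}\psi(t)\,dt\Big|^2dy. \]
The linear part of the phase in $t$ is $-r\zeta D\Ga(y)t$. By \eqref{vdc} and \eqref{subint}, the integral in $y$ is $O((1+r|\zeta|)^{-c})$. The product is therefore $O((|h|/r)^c)=O(\ep^c)$. Summing over the balls completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{orth}}
We may assume $\|A-\tilde A\|\geq\lam$. Let $g$ and $\tilde g$ be unit vectors in $L^2$ supported in $E(A,\lam)$ and $E(\tilde A,\lam)$. Put $F=T^*g$ and $\tilde F=T^*\tilde g$, and let $\tilde\cU_h$ be the translations twisted by $\tilde A$. For $|h|\leq\rho\leq1/\lam$, the adjoint form of Lemma \ref{twisted} shows that $\langle F,\tilde F\rangle$ differs by $O((\lam\rho)^c)$ from
\[ \langle\cU_hF,\tilde\cU_h\tilde F\rangle=\int F(z)\overline{\tilde F(z)}\exp\Big(-i\int_{[z-h,z]}(A-\tilde A)\Big)dz. \]
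The phase is a polynomial in $h$ with linear part $-(A-\tilde A)(z)h$. By \eqref{vdc}, the average of this expression over $|h|\leq\rho$ is at most
\[ C\int|F\tilde F|\,(1+\rho|A-\tilde A|)^{-c}\,dz\lesssim(\rho\|A-\tilde A\|)^{-c}. \]
In the last step we used H\"older's inequality and \eqref{subint}: the functions $F,\tilde F$ are supported in a fixed ball, and by Lemma \ref{smooth}(iii) they are bounded in $L^q$ for some $q>2$. Now take $\rho=(\lam\|A-\tilde A\|)^{-1/2}$. \qed

\subsection{Proof of Proposition \ref{local}}
Let $R=\lam^b$, with $b$ to be fixed in Step 2. For any fixed $C,c>0$ we have $\del^{-C}\leq R^c$ once $\lam$ is large. So errors of size $\del^{-C}R^{-c}$ are negligible compared with $\del^C$.

\subsubsection*{Step 1: a regular test function}
Take a unit vector in $L^2$ whose image under $T$ has $L^2(E')$ norm at least $\del/2$. The part of it where its modulus exceeds $t$ has $L^{q'}$ norm at most $t^{1-2/q'}$. By Lemma \ref{smooth}(iii) this part can be discarded when $t=\del^{-C}$. Dividing by $t$, we get $f_0$ with $\|f_0\|_\infty\leq1$, $\|f_0\|_2\leq1$ and $\|Tf_0\|_{L^2(E')}\geq\del^C$.

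Let $\rho=1/(\lam R)$ and $f=\int\cU_{\rho h}f_0\,\chi(h)\,dh$, where $\chi$ is a smooth probability density on the unit ball of $\R^m$. Then $|f|\leq1$, and Lemma \ref{twisted} gives $\|Tf\|_{L^2(E')}\geq\del^C$. Moreover
\begin{equation}\label{lip}
|\cU_vf(z)-\cU_{v'}f(z)|\lesssim\lam R|v-v'|\qquad\text{for }|v|,|v'|\lesssim R/\lam.
\end{equation}
To see this, write
\[ \cU_vf(z)=\int f_0(w)\exp\Big(-i\int_{[z,z+v]}A-i\int_{[z+v,w]}A\Big)\rho^{-m}\chi\Big(\frac{w-z-v}{\rho}\Big)dw. \]
When $v$ is changed to $v'$, the mollifier changes by $O(|v-v'|/\rho)$ in $L^1$. The phase changes by the integral of $\ud A$ over two triangles of area $O(|v-v'|R/\lam)$.

\subsubsection*{Step 2: averaging over nearby points}
Let $1/\lam\leq r\leq R/\lam$. For $|y|\leq2$ and $|\eta|\leq\lam$ put
\[ W(z,y,\eta)=\int\cU_{-rD\Ga(y)t}f(z)e^{ir\eta D\Ga(y)t}\psi(t)\,dt. \]
Then $|W|\leq1$, and by \eqref{lip}, $W$ has Lipschitz constant $O(R^2)$ in $(y,\eta/\lam)$. Let $0\leq\chi_0\leq1$ be smooth, equal to one for $|y|\leq1$ and supported in $|y|\leq2$. Define
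\[ \mathcal J(h)=\int_{E'}\int|W(x-\Ga(y)+rh,y,\eta(x))|^2\chi_0(y)\,dy\,dx,\qquad|h|\leq1. \]
By \eqref{arcs}, \eqref{lip} and the Cauchy--Schwarz inequality, $\del^C\lesssim\mathcal J(0)+R^3/\lam$. We claim that
\begin{equation}\label{shift}
|\mathcal J(h)-\mathcal J(0)|\lesssim R^{-1}+R^Cr^c.
\end{equation}

Split $\chi_0$ into $R^C$ nonnegative pieces $\chi_a$, with $C^1$ norms at most $R^C$ and supports of diameter $R^{-3}$. On each piece replace the second argument of $W$ by a fixed point $y_a$. Replace $\eta(x)$ by the nearest point $\eta_{a'}$ of a $\lam R^{-3}$-net with $R^C$ elements. These changes cost $O(R^{-1})$. What remains of the difference is at most
\[ \sum_{a,a'}\big\|\mu_{\chi_a}*(w_{a,a'}(\cdot+rh)-w_{a,a'})\big\|_{L^1(E')}, \]
where $w_{a,a'}$ is $|W(\cdot,y_a,\eta_{a'})|^2$ cut off to a fixed ball. Lemma \ref{smooth}(i) gives \eqref{shift}.

We now fix $b$ so small that $R^3/\lam$ and $R^Cr^c$ are $O(R^{-1})$. Then $\mathcal J(h)\geq\del^C$ for all $|h|\leq1$. Integrate in $h$ and change variables to $z=x-\Ga(y)$. Writing $Y_z=\{|y|\leq2:z+\Ga(y)\in E'\}$, we find a set $Z$ in a fixed ball, with $|Z|\geq\del^C$, such that
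\begin{equation}\label{goodz}
\int_{Y_z}\int_{|h|\leq1}|W(z+rh,y,\eta(z+\Ga(y)))|^2\,dh\,dy\geq\del^C\qquad(z\in Z).
\end{equation}
The gain is that the modulation here does not depend on $h$.

\subsubsection*{Step 3: a constant coefficient model}
Fix $z\in Z$. Let $\varphi(w)=\int_{[z,w]}A$, let $\beta$ be the alternating form $r^2\,\ud A(z)$, and put
\[ g(h)=(e^{-i\varphi}f)(z+rh)\one_{|h|\leq C},\qquad U_vg(h)=e^{-i\beta(h,v)/2}g(h+v). \]
Apply Stokes' theorem to the triangle with vertices $z$, $z+rh$, $z+rh+rv$. For the bounded $h,v$ that occur, it gives
\[ (e^{-i\varphi}\cU_{rv}f)(z+rh)=U_vg(h)+O(\lam^2r^3). \]
Thus $\|g\|_2\lesssim1$, and \eqref{goodz} becomes
\begin{equation}\label{model}
\int_{Y_z}\|W_yg\|_2^2\,dy\geq\del^C,\qquad W_y=\int U_{-D\Ga(y)t}\,e^{ir\eta(z+\Ga(y))D\Ga(y)t}\psi(t)\,dt.
\end{equation}

\subsubsection*{Step 4: the bound for $\ud A$}
We have $U_vU_w=e^{-i\beta(v,w)/2}U_{v+w}$. By \eqref{lineint}, $A$ is exact on each surface $x-\Ga(\R^n)$, so $\beta$ vanishes on the range of $D\Ga(y)$. Hence $W_y$ is a product of $n$ commuting contractions of the form
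\[ W_{y,j}=\int U_{-t\partial_j\Ga(y)}e^{ia_jt}\psi_1(t)\,dt,\qquad a_j=a_j(y)\in\R. \]

Suppose $\kappa=\beta(\partial_j\Ga(y),\partial_{j'}\Ga(y'))\neq0$. By the Stone--von Neumann theorem, the two one-parameter groups involved in $W_{y,j}$ and $W_{y',j'}$ are jointly equivalent to a direct sum of copies of multiplication by $e^{\pm i\kappa tu}$ and translation by $t$ on $L^2(\R,du)$. In that model the kernel of $W_{y,j}W_{y',j'}^*$ has modulus $|\widehat{\psi_1}(\pm\kappa u-a_j)|\,\psi_1(\pm(u-u'))$. Its Hilbert--Schmidt norm is $O(|\kappa|^{-1/2})$. So \eqref{model} and \eqref{subint} give
\begin{align*}
\del^C\leq\Big\|\int_{Y_z}W_y^*W_y\,dy\Big\|^2&\leq\iint_{Y_z\times Y_z}\|W_yW_{y'}^*\|\,dy\,dy'\\
&\lesssim\iint_{|y|,|y'|\leq2}\big(1+|D\Ga(y)^{\mathsf T}\beta D\Ga(y')|\big)^{-1/2}dy\,dy'\lesssim|\beta|^{-c}.
\end{align*}
Therefore $|\ud A(z)|\leq\del^{-C}r^{-2}$ on $Z$. Taking $r=R/\lam$ and using \eqref{sub}, we conclude that
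\begin{equation}\label{curv}
\|\ud A\|\leq\del^{-C}\lam^2R^{-2}\leq\lam^{2-b}.
\end{equation}

\subsubsection*{Step 5: the local frequency}
Now apply Steps 2 and 3 with $r=R^{1/2}/\lam$. By \eqref{curv}, $|\beta|\leq\del^{-C}/R$. Since $g$ is supported in a fixed ball, we may replace $U_v$ in \eqref{model} by ordinary translation. Then $W_y$ is a Fourier multiplier. By Plancherel's theorem there is $\zeta=\zeta(z)$ with
\[ \int_{Y_z}\big(1+|(r\eta(z+\Ga(y))-\zeta)D\Ga(y)|\big)^{-1}dy\geq\del^C. \]
We may take $\zeta(z)$ rational, and hence measurable in $z$. On a subset of $Y_z$ of measure at least $\del^C$ we then have $|(r\eta(z+\Ga(y))-\zeta(z))D\Ga(y)|\leq\del^{-C}$. Put $\xi(z)=A(z)+\zeta(z)/r$ on $Z$, and $\xi=0$ elsewhere. On the same subset, \eqref{resonant} gives
\[ |(\theta(z+\Ga(y))-\xi(z))D\Ga(y)|\leq\del^{-C}\lam R^{-1/2}\leq\lam^{1-b/3}. \]
Integrating over $z\in Z$ completes the proof. \qed

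\section{Proof of Proposition \ref{rigid}}\label{sec_rigid}

\subsection{Flags and their symmetries}
A \emph{flag} is a pair $(x,z)$ with $x=z+\Ga(y)$ for some $y$. Then $y=x^{(1)}-z^{(1)}$, where $x^{(1)}\in\R^n$ denotes the coordinates of degree one. We give the set of flags the measure $dz\,dy=dx\,dy$. A \emph{rectangle} is the set of flags lying in a product $U\times V$ of Borel sets. The \emph{unit box} is the rectangle
\[ \cB_0=\{(x,z):x^{(1)}\in[0,1)^n,\ z\in[0,1)^m\}, \]
which has measure one. If $\chi$ is a bump function equal to one on $[-1,1]^n$, then
\begin{equation}\label{bilinear}
\int_{\cB_0}\alpha(x)\beta(z)=\int_{x^{(1)}\in[0,1)^n}\alpha(x)\,\mu_\chi*(\beta\one_{[0,1)^m})(x)\,dx.
\end{equation}

Given $r>0$ and a flag $(x_0,z_0)$ with parameter $y_0$, define a matrix $M$ by
\[ \Ga(y_0+ry)=\Ga(y_0)+M\Ga(y). \]
It is triangular with diagonal entries $r^{|\alpha|}$. The maps $(x,z)\mapsto(x_0+Mx,z_0+Mz)$ form a group of \emph{symmetries}. They preserve flags and rectangles, and multiply measure by $r^n\det M$. The image of $\cB_0$ under such a map is a \emph{box of size $r$}. If we transform functions by
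\begin{equation}\label{cov}
\tilde\theta(x)=r^{-1}\theta(x_0+Mx)M,\qquad\tilde\xi(z)=r^{-1}\xi(z_0+Mz)M,
\end{equation}
then the expression $(\theta(x)-\xi(z))D\Ga(y)$ is preserved, because $MD\Ga(y)=rD\Ga(y_0+ry)$. In particular the set of pairs $(A^\sharp,A)$, $A\in\cA$, is preserved.

For $r\leq1$ the flags are tiled by boxes of size $r$: take $x_0^{(1)},z_0^{(1)}\in r\Z^n$, and then $z_0\in(z_0^{(1)},0)+M(\{0\}\times\Z^{m-n})$. The tiles that meet $\cB_0$ have diameter $O(r)$, so their total measure is $1+O(r)$.

\subsection{Exact solutions}

\begin{lemma}\label{exact}
There is $d_*$ with the following property. If $\theta,\xi$ are measurable and $(\theta(x)-\xi(z))D\Ga(y)=0$ almost everywhere on $\cB_0$, then there is $A\in\cA$ of degree less than $d_*$ such that $\xi(z)=A(z)$ and $\theta(x)=A^\sharp(x)$ almost everywhere on $\cB_0$.
\end{lemma}

Applied to $(A^\sharp,A)$, this proves the first assertion of Proposition \ref{rigid}.

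\begin{proof}
Let $V=(0,1)^m$; every flag in $V\times V$ belongs to $\cB_0$. We first show that $\theta$ and $\xi$ are essentially bounded on compact subsets of $V$. Let $\psi$ be a smooth probability density supported very near $0\in\R^n$. Write $\mu=\mu_\psi$, and $\tilde\mu$ for its reflection. By \eqref{sub}, each $v\in\R^m$ satisfies $|vD\Ga(y)|\geq c_\psi|v|$ with $\psi$-probability at least $1/2$. So almost everywhere away from $\partial V$,
\[ \one_{\{|\theta|>C_\psi t\}}\leq2\,\mu*\one_{\{|\xi|>t\}},\qquad\one_{\{|\xi|>C_\psi t\}}\leq2\,\tilde\mu*\one_{\{|\theta|>t\}}. \]
By the Fourier decay in Lemma \ref{smooth}, there is $k=k(n,d)$ such that $(\mu*\tilde\mu)^{*k}$ has a bounded density. Fix a compact subset of $V$ and take the support of $\psi$ small enough. Iteration gives, almost everywhere on that subset,
\[ \one_{\{|\theta|>C_\psi^{2k}t\}}\leq C_\psi'|\{x\in V:|\theta(x)|>t\}|. \]
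The right side is less than one for large $t$. The same argument applies to $\xi$.

The equation $\theta(z+\Ga(y))D\Ga(y)=\xi(z)D\Ga(y)$ is linear and translation invariant. For small $y$, and on a slightly smaller cube, we may therefore mollify $\theta$ and $\xi$. The right side has degree less than $d$ in $y$. Taking all derivatives of order at least $d$ in $y$ at $y=0$ gives a constant coefficient system $\mathbf L(\partial)\theta=0$, where the matrix $\mathbf L$ has $m$ columns.

Suppose $\mathbf L(\zeta)v=0$ with $\zeta,v\in\mathbb C^m$ and $v\neq0$. Then $e^{\zeta\Ga(y)}vD\Ga(y)$ is a polynomial in $y$. So $e^{\zeta\Ga(y)}$ is a rational function, which forces $\zeta=0$. Thus the $m\times m$ minors of $\mathbf L(\zeta)$ have no common zero other than $0$. By the Nullstellensatz, the ideal they generate contains all monomials of some degree $d_*$. By Cramer's rule each minor, as a differential operator, annihilates every component of $\theta$. So the mollifications of $\theta$ are polynomials of degree less than $d_*$, and $\theta$ agrees with such a polynomial $\Theta$ almost everywhere on $V$.

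In the same way, the equation $\xi(x-\Ga(y))D\Ga(y)=\theta(x)D\Ga(y)$ shows that $\xi$ agrees almost everywhere on $V$ with a polynomial $A$ of degree less than $d_*$. The identity \eqref{resonant} holds with $A^\sharp=\Theta$ on an open set, hence everywhere. Finally $(\theta(x)-A^\sharp(x))D\Ga(y)=0$ almost everywhere on $\cB_0$. Since $vD\Ga(y)$ vanishes only on a null set of $y$ when $v\neq0$, this gives $\theta(x)=A^\sharp(x)$ almost everywhere on $\cB_0$.
\end{proof}

\subsection{Regular measures}
Call a probability measure $\omega$ on $\cB_0$ \emph{$\ep$-regular} if there are measurable families of probability measures $\pi_x$ and $\pi_z'$, supported within distance $\ep$ of $x$ and $z$ respectively, such that
\begin{equation}\label{regular}
\Big|\int\alpha(x)\beta(z)\,d\omega-\int_{\cB_0}\pi_x(\alpha)\,\pi_z'(\beta)\Big|\leq\ep
\end{equation}
for all Borel $\alpha,\beta:\R^m\to[0,1]$. Here $\pi_x(\alpha)=\int\alpha\,d\pi_x$.

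\begin{lemma}\label{compact}
There are $\ep_0>0$ and $\Lambda_0$, depending only on $n$ and $d$, with the following property. If $\omega$ is $\ep_0$-regular and $|(\theta(x)-\xi(z))D\Ga(y)|\leq1$ for $\omega$-almost every flag, then some $A\in\cA$ satisfies $\omega\{|\theta(x)-A^\sharp(x)|\leq\Lambda_0\}\geq1/2$.
\end{lemma}

\begin{proof}
Otherwise, for each $k$ there is a counterexample $(\omega_k,\theta_k,\xi_k)$ with $\ep_0=1/k$ and $\Lambda_0=k$. Let $t_k$ be the infimum of those $t$ for which $\omega_k\{|\theta_k-A^\sharp|\leq t\}\geq1/2$ for some $A\in\cA$. Then $k\leq t_k<\infty$. After subtracting a suitable pair $(A^\sharp,A)$ and dividing by $t_k$, we have
\begin{gather}
|(\theta_k(x)-\xi_k(z))D\Ga(y)|\leq1/k\quad\omega_k\text{-a.e.},\qquad\omega_k\{|\theta_k|\leq2\}\geq1/2,\label{norm1}\\
\omega_k\{|\theta_k-A^\sharp|\leq1/2\}<1/2\quad\text{for every }A\in\cA.\label{norm2}
\end{gather}

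Let $\mathbb K$ be the compactification of $\R^m$ by the sphere of directions at infinity, and let $X\subset\R^m$ be a large closed cube. Let $\pi^k_x$, $\pi'^k_z$ be the families associated with $\omega_k$. Along a subsequence, the measures $dx\,(\theta_k)_*\pi_x^k$ and $dz\,(\xi_k)_*\pi_z'^k$ on $X\times\mathbb K$ converge weakly to measures $dx\,\nu_x$ and $dz\,\nu_z'$, where $\nu_x,\nu_z'$ are probability measures on $\mathbb K$.

For continuous $\alpha:X\times\mathbb K\to[0,1]$, the functions $x\mapsto\pi_x^k(\alpha(\cdot,\theta_k(\cdot)))$ then converge weakly in $L^2$, on the relevant range of $x$, to $\int\alpha(x,\cdot)\,d\nu_x$. The same holds on the side of $z$. The bilinear form \eqref{bilinear} is compact by Lemma \ref{smooth}(iii), so we may pass to these weak limits in \eqref{regular}. By the Stone--Weierstrass theorem, the law of $(x,z,\theta_k(x),\xi_k(z))$ under $\omega_k$ converges weakly to the following law $\mathbf P$. The flag $(x,z)$ is uniform in $\cB_0$, and given the flag, $\theta$ and $\xi$ are \emph{independent} with laws $\nu_x$ and $\nu_z'$.

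We show next that no mass escapes to infinity. Every point of the support of $\mathbf P$ is a limit of points satisfying the first inequality of \eqref{norm1}. If at such a point $\xi$ is finite and $\theta$ is at infinity in the direction $v$, then $vD\Ga(y)=0$. For fixed $x$ and $v$ this happens only on a null set of $y$, so this event has probability zero. The same holds with $\theta$ and $\xi$ interchanged.

By independence it follows that $\nu_x(\R^m)=\nu_z'(\R^m)\in\{0,1\}$ for almost every flag. Apply Lemma \ref{exact} to these two functions multiplied by a fixed nonzero vector. It shows that they agree with a polynomial, and hence are constant. The constant is $1$, because \eqref{norm1} gives $\mathbf P\{|\theta|\leq2\}\geq1/2$.

Hence $(\theta-\xi)D\Ga(y)=0$ almost surely. By independence, two independent samples $\theta,\theta'$ of $\nu_x$ satisfy $(\theta-\theta')D\Ga(y)=0$ for almost every flag, so $\theta=\theta'$. Thus $\nu_x$ is a point mass, and likewise so is $\nu_z'$. Lemma \ref{exact} now gives $A\in\cA$ with $\theta=A^\sharp(x)$ almost surely. By weak convergence, $\omega_k\{|\theta_k-A^\sharp|<1/2\}\to1$. This contradicts \eqref{norm2}.
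\end{proof}

\subsection{Extracting a regular measure}

\begin{lemma}\label{extract}
Let $\ep>0$ and $0<\del\leq1/2$. Let $\Omega$ be a set of flags in a fixed ball, with $|\Omega|\geq\del$. Then there are a box $\cB$ of size at most one and a set $\Omega'\subset\Omega\cap\cB$ with
\[ |\Omega'|\geq\exp(-C_\ep\log^2(1/\del)), \]
such that normalized measure on $\Omega'$ becomes $\ep$-regular when $\cB$ is mapped to $\cB_0$ by a symmetry.
\end{lemma}

\begin{proof}
Let $\kappa<1/2$ be small in terms of $\ep$, and let $\rho=\del^{C_\kappa}$ with $C_\kappa$ large. Let $v$ be the measure of a box of size $\rho^2$, and define $\vartheta>0$ by $v^{-\vartheta}=1+\kappa^2$. Thus $1/\vartheta\leq C_\ep\log(1/\del)$. For boxes $\cB$ of size at most one and rectangles $\cR\subset\cB$ of positive measure, consider
\[ \Psi(\cR,\cB)=\frac{|\Omega\cap\cR|}{|\cR|}\Big(\frac{|\cR|}{|\cB|}\Big)^\kappa|\cB|^\vartheta. \]
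Each of the three factors is at most one. Also $\sup\Psi\gtrsim\del$, since $O(1)$ boxes of size one cover $\Omega$. Choose $(\cR,\cB)$ with $(1+\kappa^2)\Psi(\cR,\cB)\geq\sup\Psi$, and let $\Omega'=\Omega\cap\cR$. Each factor is then at least $c\del$, which gives the lower bound for $|\Omega'|$.

Apply a symmetry so that $\cB=\cB_0$. Now $|\cR|\geq(c\del)^{1/\kappa}$. Let $\omega$ and $\iota$ be the normalized measures on $\Omega'$ and $\cR$. Near-maximality says that for every rectangle $\cR'$ and every box $\cB'\supset\cR'\cap\cR$ of size at most one,
\begin{equation}\label{spread}
\omega(\cR')\leq(1+\kappa^2)\,\iota(\cR')^{1-\kappa}|\cB'|^{\kappa-\vartheta}.
\end{equation}
We verify \eqref{regular} in three steps.

First take $\cB'=\cB_0$. Since $t^{1-\kappa}\leq t+\kappa$, we get $\omega(\cR')\leq\iota(\cR')+O(\kappa)$. The complement of a rectangle is a disjoint union of two rectangles, so $|\omega(\cR')-\iota(\cR')|\lesssim\kappa$. Integrating over level sets gives
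\begin{equation}\label{step1}
\int\alpha(x)\beta(z)\,d\omega=\int\alpha(x)\beta(z)\,d\iota+O(\kappa).
\end{equation}

Next, let $\cR$ be the set of flags in $U\times V$, with $U$ contained in a fixed ball. Tile $\R^m$ by Euclidean cubes of side $\rho$. Let $\pi_x$ be normalized Lebesgue measure on the intersection of $U$ with the cube containing $x$, or on the whole cube if this intersection is null. Define $\pi_z'$ from $V$ in the same way. Put $\tilde\alpha(x)=\pi_x(\alpha)$ and $\tilde\beta(z)=\pi_z'(\beta)$. We may assume that $x^{(1)}\in[0,1)^n$ on $U$ and that $V\subset[0,1)^m$. The functions $(\alpha-\tilde\alpha)\one_U$ and $(\beta-\tilde\beta)\one_V$ have mean zero on each cube. By \eqref{bilinear} and Lemma \ref{smooth}(ii),
\begin{equation}\label{step2}
\int\alpha(x)\beta(z)\,d\iota=\int\tilde\alpha(x)\tilde\beta(z)\,d\iota+O(\rho^c/|\cR|).
\end{equation}
We choose $C_\kappa$ so that $\rho\leq\kappa$ and $\rho^c\leq\kappa(c\del)^{1/\kappa}$. The error is then $O(\kappa)$.

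Finally, let $\cB_j$ be the tiles of size $\rho^2$ that meet $\cB_0$, and put $\iota_j=\iota(\cB_j)$. Apply \eqref{spread} with $\cR'=\cB'=\cB_j$ and sum in $j$. By the weighted arithmetic--geometric mean inequality,
\[ \iota_j^{1-\kappa}v^\kappa\leq(1-2\kappa)\iota_j+2\kappa\sqrt{\iota_jv}=(1-\kappa)\iota_j+\kappa v-\kappa(\sqrt{\iota_j}-\sqrt v)^2. \]
Hence
\[ (1+\kappa^2)^{-2}\leq\sum_j\iota_j^{1-\kappa}v^\kappa\leq1+C\kappa\rho^2-\kappa\sum_j(\sqrt{\iota_j}-\sqrt v)^2. \]
So $\sum_j(\sqrt{\iota_j}-\sqrt v)^2\lesssim\kappa$, and the Cauchy--Schwarz inequality gives $\sum_j|\iota_j-v|\lesssim\sqrt\kappa$. The function $\tilde\alpha(x)\tilde\beta(z)$ is constant on $\cB_j$ unless $x$ or $z$ comes within $O(\rho^2)$ of the boundary of a cube of side $\rho$. Those exceptional tiles have total measure $O(\rho)$. Therefore
\begin{equation}\label{step3}
\int\tilde\alpha(x)\tilde\beta(z)\,d\iota=\int_{\cB_0}\tilde\alpha(x)\tilde\beta(z)+O(\sqrt\kappa).
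\end{equation}
For small $\kappa$, the estimates \eqref{step1}, \eqref{step2} and \eqref{step3} show that $\omega$ is $\ep$-regular.
\end{proof}

\subsection{Completion of the proof}
Dividing $\theta$ and $\xi$ by $t$, we may assume $t=1$ in Proposition \ref{rigid}. Apply Lemma \ref{extract} with $\ep=\ep_0$ to $\Omega=\Omega(E',\xi,1)$, regarded as a set of flags. The resulting box has size $r\geq\exp(-C\log^2(1/\del))$. Since it meets $\Omega$, its parameter $y_0$ is $O(1)$, and so its matrix satisfies $\|M^{-1}\|\lesssim r^{-C}$.

Transform $\theta$ and $\xi$ by \eqref{cov}, apply Lemma \ref{compact}, and transform back. We obtain $A\in\cA$ such that
\[ |\theta(x)-A^\sharp(x)|\lesssim r^{-C}\Lambda_0 \]
on a subset of $\Omega'$ of measure at least $|\Omega'|/2$. All these flags have $x\in E'$ and $|y|\leq2$. So the points $x\in E'$ at which this inequality holds have measure $\gtrsim|\Omega'|$. This proves Proposition \ref{rigid}, and completes the proofs of Theorems \ref{single} and \ref{main}. \qed

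\begin{thebibliography}{99}

\bibitem{AMPY} T. C. Anderson, D. Maldague, L. B. Pierce and P.-L. Yung, \emph{On polynomial Carleson operators along quadratic hypersurfaces}, J. Geom. Anal. \textbf{34} (2024), Paper No. 321.

\bibitem{AS} S. Arora and M. Sudan, \emph{Improved low-degree testing and its applications}, Combinatorica \textbf{23} (2003), 365--426.

\bibitem{Bec} L. Becker, \emph{A degree one Carleson operator along the paraboloid}, arXiv:2312.01134.

\bibitem{BGH} D. Beltran, S. Guo and J. Hickman, \emph{On a planar Pierce--Yung operator}, arXiv:2407.07563.

\bibitem{Car} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. \textbf{116} (1966), 135--157.

\bibitem{DR} J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. \textbf{84} (1986), 541--561.

\bibitem{Fef} C. Fefferman, \emph{Pointwise convergence of Fourier series}, Ann. of Math. \textbf{98} (1973), 551--571.

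\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988), 110--125.

\bibitem{GLY} L. Grafakos, L. Liu and D. Yang, \emph{Vector-valued singular integrals and maximal functions on spaces of homogeneous type}, Math. Scand. \textbf{104} (2009), 296--310.

\bibitem{GPRY} S. Guo, L. B. Pierce, J. Roos and P.-L. Yung, \emph{Polynomial Carleson operators along monomial curves in the plane}, J. Geom. Anal. \textbf{27} (2017), 2977--3012.

\bibitem{HL1} M. Hsu and V. Lie, \emph{On a Carleson-Radon transform (the non-resonant setting)}, arXiv:2411.01660.

\bibitem{HL2} M. Hsu and V. Lie, \emph{On the resonant Carleson-Radon transform in all dimensions. The degree one resonant case}, arXiv:2606.27219.

\bibitem{Hunt} R. A. Hunt, \emph{On the convergence of Fourier series}, Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, 235--255.

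\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th IEEE Symposium on Foundations of Computer Science, 2023.

\bibitem{LT} M. Lacey and C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. \textbf{7} (2000), 361--370.

\bibitem{Lie} V. Lie, \emph{The polynomial Carleson operator}, Ann. of Math. \textbf{192} (2020), 47--163.

\bibitem{Lie2} V. Lie, \emph{A note on the polynomial Carleson operator in higher dimensions}, preprint, 2017.

\bibitem{PY} L. B. Pierce and P.-L. Yung, \emph{A polynomial Carleson operator along the paraboloid}, Rev. Mat. Iberoam. \textbf{35} (2019), 339--422; arXiv:1505.03882.

\bibitem{Sjo} P. Sj\"olin, \emph{Convergence almost everywhere of certain singular integrals and multiple Fourier series}, Ark. Mat. \textbf{9} (1971), 65--90.

\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton Univ. Press, 1993.

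\bibitem{SW} E. M. Stein and S. Wainger, \emph{Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. \textbf{8} (2001), 789--800.

\bibitem{Zhang} J. Zhang, \emph{Oscillatory integral operators along the paraboloid and applications}, arXiv:2610.14841.

\bibitem{Zhu} A. Zhu, \emph{Homogeneous polynomial Carleson operators along the paraboloid}, arXiv:2611.05931.

\bibitem{ZK} P. Zorin-Kranich, \emph{Maximal polynomial modulations of singular integrals}, Adv. Math. \textbf{386} (2021), Paper No. 107832.

\end{thebibliography}
\end{document}
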